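\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakk}{\mathfrak{k}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\frakt}{\mathfrak{t}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\AV}{\mathrm{AV}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\gr}{\mathrm{gr}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

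\title[Discrete decomposability]{Discrete decomposability for restrictions
of unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the restriction of an irreducible unitary representation of a real
reductive group to a reductive subgroup. We prove that either the underlying
Harish-Chandra module splits into irreducible modules for the subgroup, or
the Casimir operator of the subgroup has absolutely continuous spectrum on a
half-line. This settles conjectures of Kobayashi on discrete decomposability
and admissibility.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected real reductive group with a Cartan involution
$\theta$, and let $G'$ be a closed, connected, $\theta$-stable subgroup whose
Lie algebra is algebraic. Write $\frakg$ and $\frakg'$ for the Lie algebras,
and $K$ and $K'$ for the maximal compact subgroups fixed by $\theta$. Let
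$\pi$ be an irreducible unitary representation of $G$, and let $V$ be its
Harish-Chandra module. There are four natural ways to say that the branching
law from $G$ to $G'$ is discrete:
\begin{enumerate}[(A)]
\item $\pi|_{G'}$ is a Hilbert direct sum of irreducible representations;
\item $V$ is a direct sum of irreducible $(\frakg',K')$-modules;
\item (A) holds and all multiplicities are finite;
\item every $K'$-type has finite multiplicity in $\pi$.
\end{enumerate}
The first two are called \emph{analytic} and \emph{algebraic discrete
decomposability}, and the last two \emph{$G'$-admissibility} and
\emph{$K'$-admissibility}. Their theory is due to Kobayashi \cite{Ko94},
\cite{Ko98a}, \cite{Ko98b}, \cite{Ko00}, who proved that
\begin{equation}\label{eqknown}
\mathrm{(D)}\Rightarrow\mathrm{(B)}\Rightarrow\mathrm{(A)}
\quad\text{and}\quad \mathrm{(D)}\Rightarrow\mathrm{(C)}.
\end{equation}
Conditions (B) and (D) can be tested on invariants of $V$, and this has led
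to the classifications in \cite{KO12} and \cite{KO15}. Their failure,
however, was not known to produce any continuous spectrum.

Kobayashi conjectured that (C) implies (D), and that for a symmetric pair
(A) implies (B) and forces finite multiplicities; see \cite{Ko00} and the
survey \cite{Ko24}. Special cases, notably for square integrable $\pi$, are
treated in \cite{ZL} and \cite{DGV}. The closest general work that we know
is by Kitagawa \cite{Ki}, who describes the support of the center
$Z(\frakg')$ of $U(\frakg')$ on $V$ and draws consequences for the
continuous spectrum. In this paper we prove that
\[
\mathrm{(A)}\Leftrightarrow\mathrm{(B)}\quad\text{and}\quad
\mathrm{(C)}\Leftrightarrow\mathrm{(D)}
\]
for every $\pi$ and every $G'$, see Corollaries \ref{CorAB} and \ref{CorCD}.
For a symmetric pair all four conditions are equivalent, see
Theorem \ref{ThmSym}. Behind these statements is a dichotomy,
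Theorem \ref{ThmMain}: if (B) fails, then the spectral measure of the Casimir
operator of $G'$ at \emph{every} non-zero $v\in V$ has a non-zero real
analytic density on a half-line.

\smallskip

Our proof shares an ingredient with an argument of Loke and Savin \cite{LS}. They restrict
the spherical function of a minimal representation to the smaller member
$G'$ of a dual pair. The exponents of the large group place it in $L^p(G')$
for some $p<2$. Its spherical transform is therefore defined, and non-zero,
on a tube around the unitary axis, and it follows that $Z(\frakg')$ acts
freely on the spherical vector. In short, asymptotics on the large group
control the spectral transform on the subgroup, and the transform determines
the $Z(\frakg')$-module generated by the vector.

Like them, we restrict matrix coefficients, but for arbitrary $\pi$ and $G'$. The restricted matrix
coefficients need not be tempered, so their decay is of no use. What the
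asymptotic expansions on $G$ do give is that the matrix coefficient at
$\exp(\zeta X)$, for $\theta X=-X$, continues in $\zeta$ to a sector,
uniformly in $X$. This allows us to apply complex scaling, the method of
Aguilar, Balslev and Combes \cite{AC}, \cite{BC}, which Mazzeo and Vasy
\cite{MV} adapted to symmetric spaces. The outcome is that the spectral
measure of any $v\in V$ is real analytic at high energy. If the restriction
is discrete, then this part of the measure is zero, and so $v$ has compact
spectrum. We may then apply to $v$ any entire function of the infinitesimal
character. A function that is periodic under the weights of $\frakg$ commutes
with $\frakg$, so it is a scalar by Schur's lemma. Hence the spectrum of $v$
is finite, and (B) follows.

\smallskip

The two algebraic steps are postponed to the last two sections. Periodic
functions are treated in Section \ref{SecPeriodic}, by means of an identity
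of Kostant \cite{Kos} and Bernstein and Gelfand \cite{BG}. In
Section \ref{SecSym} we pass from (B) to (D) for symmetric pairs. That step
is elementary, and is modelled on Kobayashi's treatment of the modules
$A_{\frakq}(\lambda)$ in \cite{Ko98b}.

\smallskip

A word on the hypotheses. By algebraic we mean that $\ad(\frakg')\subset
\End(\frakg)$ is the Lie algebra of an algebraic group. This is automatic if
$G'$ is semisimple or symmetric. Connectedness is only a convenience, since
the four conditions are unchanged on passing to subgroups of finite index.
Finally, (B) does not imply (D) for general pairs, as the trivial subgroup
shows.

\section{Reductive pairs}

\subsection{} \label{SecNotation}
The group $G$ is in the Harish-Chandra class, and need not be linear. Let
$\frakg=\frakk\oplus\frakp$ and $\frakg'=\frakk'\oplus\frakp'$ be the Cartan
decompositions. Fix an invariant, $\theta$-invariant symmetric form $B$ on
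$\frakg$, positive definite on $\frakp$ and negative definite on $\frakk$.
Enveloping algebras are complexified, and $u\mapsto u^*$ is the anti-linear
anti-automorphism of $U(\frakg)$ such that $X^*=-X$ for $X\in\frakg$.

Let $\frakt$ be the complexification of a $\theta$-stable Cartan subalgebra
of $\frakg'$, and let $W$ be its Weyl group in $\frakg'_{\bbC}$. The form $B$
is positive definite on $\frakt_{\bbR}=i(\frakt\cap\frakk')+
(\frakt\cap\frakp')$. By the Harish-Chandra isomorphism we write
\[
Z=Z(\frakg')=\bbC[\frakt^*]^W=\bbC[y_1,\ldots,y_n],
\qquad \calX=\frakt^*/W\cong\bbC^n .
\]
Let $\Sigma\subset\frakt_{\bbR}^*$ be the set of weights of $\frakt$ on
$\frakg_{\bbC}$. Since $\frakg'$ is algebraic, $\Sigma$ generates a lattice
in its real span. The orthogonal complement of that span is fixed by $W$. We
may therefore fix a $W$-stable lattice $\Lambda\subset\frakt^*_{\bbR}$ of full
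rank that contains $\Sigma$.

Choose orthonormal bases $X_i$ of $\frakp'$ for $B$, and $T_j$ of $\frakk'$
for $-B$. The negative of the Casimir element of $\frakg'$ is
\[
L=-\sum_i X_i^2+\sum_j T_j^2\in Z .
\]
As a polynomial, $L(\lambda)=B(\rho,\rho)-B(\lambda,\lambda)$, where $\rho$
is the half sum of a set of positive roots of $\frakg'_{\bbC}$. On a
$K'$-type $\tau$ the element $-\sum T_j^2$ acts by a scalar $c_\tau\geq0$.

\subsection{}
Let $\calH$ be the Hilbert space of $\pi$. Decompose $\pi|_{G'}$ as a direct
integral of irreducible representations and sort them by infinitesimal
character. This gives a projection valued measure on $\calX$ that commutes
with $G'$. For $v\in\calH$ let $\mu_v$ be the resulting positive measure on
$\calX$. Its support $S(v)$ is the \emph{spectrum} of $v$.

Every function $\phi\in L^2(\mu_v)$ can be applied to $v$, and $\|\phi
v\|^2=\int|\phi|^2d\mu_v$. If $v$ is smooth for $G'$ and $\phi\in Z$, then
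this is the usual action. A bounded $\phi$ commutes with $G'$, so it
preserves the $G'$-smooth vectors. The function $L$ is real almost
everywhere, and we let $\nu_v$ be the measure on $\bbR$ obtained by pushing
$\mu_v$ forward by $L$. Every $v\in V$ is a finite sum of $K'$-isotypic
vectors $v_\tau\in V$, and $\nu_v=\sum\nu_{v_\tau}$.

\begin{lemma} \label{LBounded}
Let $\tau$ be a $K'$-type.
\begin{enumerate}[(i)]
\item If an irreducible unitary representation of $G'$ contains $\tau$, then
$L$ acts on it by a scalar that is at least $-c_\tau$.
\item If $v\in V$ is of type $\tau$ and $\nu_v$ has bounded support, then
$S(v)$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be a unit vector of type $\tau$ in an irreducible unitary
representation with infinitesimal character $\lambda$. Then
$L(\lambda)=\sum\|X_iw\|^2-c_\tau$, which gives (i).

The Laplacian $D=-\sum X_i^2-\sum T_j^2$ acts on $w$ by
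$L(\lambda)+2c_\tau$. By \cite[Section 6]{N}, for each $u\in U(\frakg')$
there are constants $C$ and $m$, independent of the representation, such that
$\|uw\|\leq C\|(1+D)^mw\|$. Taking $u=y_j$ we see that a bound on
$L(\lambda)$ gives a bound on every $y_j(\lambda)$. Almost every
representation, with respect to the spectral measure of $v$, contains $\tau$.
This gives (ii).
\end{proof}

\subsection{}
Let $(\tau,E)$ be a finite dimensional unitary representation of $K'$. A
smooth function $F\colon G'\to\End(E)$ is \emph{$\tau$-spherical} if
$F(k_1gk_2)=\tau(k_1)F(g)\tau(k_2)$. We let $L$ act on such functions as a
left invariant differential operator, and we compare it with the Euclidean
Laplacian $\Delta$ of $\frakp'$. Let $\frakp'_{\mathrm{reg}}$ be the set of
regular elements of $\frakp'$. Its complement has measure zero.

\begin{lemma} \label{LRadial}
There are continuous functions $b\colon\frakp'_{\mathrm{reg}}\to\frakp'$ and
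$c\colon\frakp'_{\mathrm{reg}}\to\End(\End(E))$ with the following
properties.
\begin{enumerate}[(i)]
\item If $F$ is $\tau$-spherical and $f(X)=F(\exp X)$, then on
$\frakp'_{\mathrm{reg}}$
\[
(LF)(\exp X)=-\Delta f(X)+b(X)\cdot\nabla f(X)+c(X)f(X).
\]
\item The functions $b(\zeta X)$ and $c(\zeta X)$ of $\zeta>0$ extend
holomorphically to $|\arg\zeta|<\pi/4$. The extensions are continuous in $X$
and uniformly bounded in $X$ and $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fraka'\subset\frakp'$ be maximal abelian. Below, $\alpha$ runs over the
positive restricted roots, repeated according to multiplicity. There are an
orthonormal basis $Y_\alpha$ of the complement of $\fraka'$ in $\frakp'$, and
elements $T_\alpha\in\frakk'$, such that for $H\in\fraka'$
\[
[H,T_\alpha]=\alpha(H)Y_\alpha,\qquad [H,Y_\alpha]=\alpha(H)T_\alpha,\qquad
[T_\alpha,Y_\alpha]=H_\alpha .
\]
Here $H_\alpha\in\fraka'$ is dual to $\alpha$. Fix a regular dominant $H$,
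and abbreviate $s=\alpha(H)$ and $t=\tau(T_\alpha)$. We have
$\Ad(\exp(-H))T_\alpha=\cosh(s)T_\alpha-\sinh(s)Y_\alpha$. Solving for
$Y_\alpha$ and squaring gives
\[
(Y_\alpha^2F)(\exp H)=\coth(s)\,\partial_{H_\alpha}f+
\frac{t^2f-2\cosh(s)\,tft+\cosh^2(s)\,ft^2}{\sinh^2(s)},
\]
where the right side is evaluated at $H$. On the other hand
$f(\Ad(k)X)=\tau(k)f(X)\tau(k)^{-1}$. Differentiating this twice along
$T_\alpha$ gives
\[
\partial_{Y_\alpha}^2f=\frac1s\,\partial_{H_\alpha}f+
\frac{t^2f-2tft+ft^2}{s^2}.
\]
The second derivatives along $\fraka'$ are the same for $F$ and $f$, and
$\sum T_j^2$ acts by a constant matrix. Thus (i) holds at $H$, with
coefficients that are fixed linear combinations of $1$ and of the functions
\[
\coth(s)-\frac1s,\qquad \frac{\cosh^k(s)}{\sinh^2(s)}-\frac1{s^2}
\quad(k=0,1,2),
\]
evaluated at $s=\alpha(H)$. These functions are holomorphic at $0$, and they
are holomorphic and bounded on $|\arg s|<\pi/4$. The sums over $\alpha$ are
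invariant under the centralizer of $\fraka'$ in $K'$. So $b$ and $c$ extend
to $\frakp'_{\mathrm{reg}}$ by $K'$-equivariance, and the lemma follows.
\end{proof}

\section{Matrix coefficients}

\subsection{}
In this subsection we work on the large group. Let $\tilde E\subset V$ be a
finite dimensional $K$-stable subspace, and let $\Phi(g)\in\End(\tilde E)$ be
the compression of $\pi(g)$ to $\tilde E$. Let $\fraka\subset\frakp$ be
maximal abelian, with a set $\Pi$ of simple restricted roots and closed
dominant chamber $\fraka^+$. For $H\in\fraka_{\bbC}$ put
\[
z(H)=(e^{-\alpha(H)})_{\alpha\in\Pi}\in\bbC^\Pi .
\]
We use the expansions of matrix coefficients along the walls, due to
Harish-Chandra and to Casselman and Mili\v{c}i\'c \cite[Section 6]{CM}; see
also \cite[Chapter VIII]{Kn}. They say that every point of the cube
$[0,1]^\Pi$ has an open neighborhood $U\subset\bbC^\Pi$ such that
\begin{equation}\label{eqCM}
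\Phi(\exp H)=\sum_j p_j(H)\,e^{\lambda_j(H)}\,\Phi_j(z(H))
\qquad (H\in\fraka^+,\ z(H)\in U).
\end{equation}
The sum is finite, the $p_j$ are polynomials, $\lambda_j\in\fraka_{\bbC}^*$,
and the $\Phi_j$ are holomorphic on $U$.

\begin{lemma} \label{LSector}
There are positive constants $\delta\leq\pi/8$, $C$ and $R_0$ with the
following property. For every $X\in\frakp$, the function $\Phi(\exp\zeta X)$
of $\zeta>0$ extends holomorphically to $|\arg\zeta|<2\delta$, and there
\[
\|\Phi(\exp\zeta X)\|\leq Ce^{R_0|\zeta||X|}.
\]
\end{lemma}

\begin{proof}
After conjugating by $K$ we may assume that $X=H\in\fraka^+$. Cover the cube
by finitely many neighborhoods $U$ as above, shrunk so that the $\Phi_j$ are
bounded. There is an $\epsilon>0$ such that every polydisc of radius
$\epsilon$ centered in the cube lies in one of them. For $s\geq0$ and
$|\arg\zeta|\leq\pi/4$ we have
\[
|e^{-\zeta s}-e^{-|\zeta|s}|\leq|\arg\zeta|,
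\]
as one sees by differentiating in $\arg\zeta$. Take $\delta\leq\epsilon/4$.

Given $r>0$, choose $U$ containing the polydisc centered at $z(rH)$. Then
$z(\zeta H)\in U$ whenever $|\arg\zeta|<2\delta$ and $|\zeta|$ lies in a
small interval around $r$. On this region \eqref{eqCM} defines a holomorphic
extension. Two such extensions agree on the overlap of their regions, since
they agree on its real points. The bound holds because only finitely many
$p_j$, $\lambda_j$ and $\Phi_j$ occur.
\end{proof}

\subsection{} \label{SecFree}
Assume that $d=\dim\frakp'>0$, and fix $R>0$ and a finite dimensional Hilbert
space $E$. Let $\calB$ be the Banach space of measurable functions
$u\colon\frakp'\to\End(E)$ such that $e^{-R|X|}u(X)$ is essentially bounded.
Let $\calB^1$ be the Banach space of $C^1$ functions that lie in $\calB$
together with their first derivatives.

For $\Re\kappa>0$ let $g_\kappa$ be the decaying fundamental solution of
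$\kappa^2-\Delta$. With $\omega=\kappa/|\kappa|$ we have
$g_\kappa(X)=|\kappa|^{d-2}g_\omega(|\kappa|X)$. The functions $g_\omega$ and
$\nabla g_\omega$ are locally integrable and decay exponentially, uniformly
for $|\arg\omega|\leq(\pi-\delta)/2$. Hence there are $\kappa_0>R$ and $C$
such that
\[
\int_{\frakp'}(|g_\kappa|+|\nabla g_\kappa|)\,e^{R|X|}dX\leq C|\kappa|^{-1}
\]
on the region
\[
\Omega=\{\kappa: |\kappa|>\kappa_0,\ |\arg\kappa|<(\pi-\delta)/2\}.
\]
Thus convolution with $g_\kappa$ is an operator
$G_\kappa\colon\calB\to\calB^1$ of norm $O(|\kappa|^{-1})$, holomorphic in
$\kappa\in\Omega$. Integration by parts shows that
$G_\kappa(\kappa^2-\Delta)u=u$ if $u\in\calB^1$ and $\Delta u\in\calB$.

\begin{prop} \label{PAnalytic}
For every $v\in V$ there is an $x_0$ such that, on $(x_0,\infty)$, the measure
$\nu_v$ has a real analytic density.
\end{prop}

\begin{proof}
We may assume that $v$ is of a single $K'$-type $\tau$. If $\frakp'=0$, then
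$\nu_v$ is a point mass, so assume $\frakp'\neq0$. Let $E$ be the span of
$K'v$, let $\iota\colon E\to\calH$ be the inclusion, and put
\[
f(X)=\iota^*\pi(\exp X)\iota,\qquad \calR(\kappa)=\iota^*(L+\kappa^2)^{-1}\iota .
\]
By Lemma \ref{LBounded}(i), $\calR$ is defined and holomorphic for
$\Re\kappa>0$ and $|\kappa|^2>c_\tau$, and
\begin{equation}\label{eqStieltjes}
\langle\calR(\kappa)v,v\rangle=\int\frac{d\nu_v(x)}{x+\kappa^2}.
\end{equation}
We shall continue $\calR$ across the imaginary axis.

Since $\frakp'\subset\frakp$, Lemma \ref{LSector} applies to $f$. Let
$\delta$ be as in that lemma, and let
\[
\Gamma=\{\zeta: 1/2<|\zeta|<2,\ |\arg\zeta|<2\delta\}.
\]
Take $R\geq2R_0$. Then the functions $f_\zeta(X)=f(\zeta X)$, for
$\zeta\in\Gamma$, are bounded in $\calB$ and pointwise holomorphic in
$\zeta$. By Cauchy's formula they form a holomorphic family in $\calB$. We
also take $R$ so large that the differential of $\exp$ at $\zeta X$, in left
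invariant coordinates, is $O(e^{R|X|})$ for real $\zeta\in\Gamma$. In the
same way, by Lemma \ref{LRadial}(ii), the operators
\[
\calW_\zeta=\zeta\,b(\zeta X)\cdot\nabla+\zeta^2c(\zeta X)\colon
\calB^1\to\calB
\]
form a bounded holomorphic family on $\Gamma$. Increase $\kappa_0$ so that
$\kappa_0^2>c_\tau$, and so that $G_\kappa\calW_\zeta$ has norm at most $1/2$
on $\calB^1$ for all $\zeta\in\Gamma$ and $\kappa\in\Omega$. Then
\[
\Psi(\zeta,\kappa)=\zeta^2\left[(1+G_\kappa\calW_\zeta)^{-1}G_\kappa
f_\zeta\right](0)
\]
is holomorphic on $\Gamma\times\Omega$.

Now let $\kappa>2\kappa_0$ be real. The map $j=(L+\kappa^2)^{-1}\iota$ is
$K'$-equivariant, and its values are smooth vectors for $G'$. Hence
$F(g)=\iota^*\pi(g)j$ is a $\tau$-spherical function on $G'$. It is bounded,
as are its left invariant derivatives, and
$(L+\kappa^2)F(g)=\iota^*\pi(g)\iota$. For real $\zeta\in\Gamma$ put
$u_\zeta(X)=F(\exp\zeta X)$. Then $u_\zeta\in\calB^1$ by the choice of $R$,
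and Lemma \ref{LRadial}(i) gives
\[
(\zeta^2\kappa^2-\Delta+\calW_\zeta)u_\zeta=\zeta^2f_\zeta
\]
almost everywhere. In particular $\Delta u_\zeta\in\calB$. Apply
$G_{\zeta\kappa}$, solve for $u_\zeta$, and evaluate at $0$. Since
$u_\zeta(0)=\calR(\kappa)$, we obtain
\begin{equation}\label{eqScaling}
\calR(\kappa)=\Psi(\zeta,\zeta\kappa).
\end{equation}
The right side is holomorphic in $\zeta\in\Gamma$. Hence \eqref{eqScaling}
holds for all $\zeta\in\Gamma$.

Take $\zeta=e^{-i\delta}$. The right side of \eqref{eqScaling} is now
holomorphic for $|\kappa|>\kappa_0$ and
$-\delta<\arg\kappa<(\pi+\delta)/2$. So $\calR$ continues holomorphically
across the ray $i(\kappa_0,\infty)$. The choice $\zeta=e^{i\delta}$ does the
same for the opposite ray. By \eqref{eqStieltjes}, the Stieltjes transform of
$\nu_v$ continues holomorphically across $(\kappa_0^2,\infty)$ from the upper
and from the lower half-plane. By the Stieltjes inversion formula, $\nu_v$
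has a density on that half-line, equal to the difference of the two
continuations divided by $2\pi i$.
\end{proof}

\section{Main results}

\subsection{}
We combine Proposition \ref{PAnalytic} with Proposition \ref{PCompact}, which
is proved in the next section.

\begin{thm} \label{ThmMain}
Let $\pi$ be an irreducible unitary representation of $G$. Exactly one of the
following holds.
\begin{enumerate}[(I)]
\item $V$ is a direct sum of irreducible $(\frakg',K')$-modules. Their
infinitesimal characters are all represented in one coset
$\lambda_0+\Lambda$.
\item For every non-zero $v\in V$ there is a half-line $(x_0,\infty)$ on
which $\nu_v$ has a real analytic density that is not identically zero.
\end{enumerate}
\end{thm}

\begin{proof}
In case (I) every $\nu_v$ has finite support, so (II) fails. Conversely,
suppose that (II) fails. By Proposition \ref{PAnalytic} there is a non-zero
$v\in V$ such that $\nu_v$ vanishes on a half-line $(x_0,\infty)$. The same
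is then true for each $K'$-isotypic component of $v$. By
Lemma \ref{LBounded}, these components have compact spectrum.
Proposition \ref{PCompact} now gives (I).
\end{proof}

\begin{cor} \label{CorAB}
The restriction $\pi|_{G'}$ is a Hilbert direct sum of irreducible
representations if and only if $V$ is a direct sum of irreducible
$(\frakg',K')$-modules.
\end{cor}

\begin{proof}
If (A) holds, then every $\nu_v$ is atomic, so we are in case (I). The
converse is part of \eqref{eqknown}.
\end{proof}

\begin{cor} \label{CorCD}
The representation $\pi$ is $G'$-admissible if and only if it is
$K'$-admissible.
\end{cor}

\begin{proof}
Assume (C). Then we are in case (I). Let $\tau$ be a $K'$-type, and consider
an irreducible summand of $\pi|_{G'}$ that contains $\tau$. Some vector of
$V$ has a non-zero projection on it, so its infinitesimal character is
represented by some $\lambda\in\lambda_0+\Lambda$. Take real and imaginary
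parts with respect to $\frakt_{\bbR}^*$. Then $\Im\lambda=\Im\lambda_0$, and
Lemma \ref{LBounded}(i) gives
\[
|\Re\lambda|^2\leq c_\tau+|\rho|^2+|\Im\lambda_0|^2 .
\]
This leaves finitely many $\lambda$. By Harish-Chandra's theorems, each of
them belongs to finitely many irreducible representations of $G'$, and each
such representation contains $\tau$ finitely often. Since the multiplicities
in $\pi|_{G'}$ are finite, (D) follows. The converse is part of
\eqref{eqknown}.
\end{proof}

\subsection{} \label{SecSymStatement}
Now let $\sigma$ be an involution of $G$ that commutes with $\theta$, and let
$G'$ be the identity component of its fixed group. We choose $B$ invariant
under $\sigma$. Let $V_0\subset V$ be a non-zero finite dimensional
$K$-stable subspace, and filter $V$ by the subspaces $U_m(\frakg)V_0$. Then
$\gr V$ is a $K$-equivariant $S(\frakp_{\bbC})$-module generated by $V_0$.
Its support is the associated variety $\AV(V)\subset\frakp_{\bbC}$, where we
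use $B$ to identify $\frakp_{\bbC}$ with its dual. It is a finite union of
nilpotent $K_{\bbC}$-orbits \cite{Vo}.

\begin{thm} \label{ThmSym}
For a symmetric pair, each of the conditions {\rm(A)}, {\rm(B)}, {\rm(C)} and
{\rm(D)} is equivalent to
\begin{equation}\label{eqQuadric}
B(\xi,\sigma\xi)=0\quad\text{for all }\xi\in\AV(V).
\end{equation}
\end{thm}

\begin{proof}
We know that (D) implies (C), that (C) implies (A), and that (A) implies (B).
Assume (B). Then a monic polynomial in $L$ annihilates $V_0$. Hence a power
of the symbol of $L$ annihilates the generators of $\gr V$, and so the symbol
vanishes on $\AV(V)$. (This observation is from \cite{Ko98b}.) The symbol at
$\xi$ is $-\frac12(B(\xi,\xi)+B(\xi,\sigma\xi))$, and $B(\xi,\xi)=0$ for
nilpotent $\xi$. Thus \eqref{eqQuadric} holds. Finally, \eqref{eqQuadric}
implies (D) by Proposition \ref{PSym}.
\end{proof}

In particular, the classifications in \cite{KO12} and \cite{KO15}, which
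concern condition (B), decide when the unitary branching law has a continuous
part. We record the case of tensor products. Its algebraic counterpart is in
\cite{KO15}.

\begin{cor}
Let $G$ be simple, and let $\pi_1$ and $\pi_2$ be infinite dimensional
irreducible unitary representations of $G$. Then $\pi_1\otimes\pi_2$ is a
Hilbert direct sum of irreducible representations if and only if $G$ is of
Hermitian type and $\pi_1$ and $\pi_2$ are both highest weight or both lowest
weight representations.
\end{cor}

\begin{proof}
Apply Theorem \ref{ThmSym} to the diagonal subgroup of $G\times G$.
Condition \eqref{eqQuadric} says that the linear spans of the two associated
varieties are orthogonal. These spans are non-zero $K$-submodules of
$\frakp_{\bbC}$. They are orthogonal exactly when $G$ is of Hermitian type
and both are equal to $\frakp^+$, or both are equal to $\frakp^-$. An
associated variety lies in one of $\frakp^\pm$ exactly when the weights of
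the center of $K$ are bounded on the corresponding side, that is, when the
module has a highest, respectively lowest, weight.
\end{proof}

\section{Periodic multipliers} \label{SecPeriodic}

Here we show that a single vector with compact spectrum forces $V$ to
decompose discretely.

\subsection{}
The following identity goes back to Kostant \cite{Kos}. In this form it is
due to Bernstein and Gelfand \cite{BG}.

\begin{lemma} \label{LKostant}
Let $z_j$ and $z_j'$ be finitely many elements of $Z$ such that $\sum_j
z_j(\lambda+\mu)z'_j(\lambda)=0$ for all $\lambda\in\frakt^*$ and
$\mu\in\Sigma$. Then $\sum_j z_jXz'_j=0$ in $U(\frakg)$, for all
$X\in\frakg$.
\end{lemma}

\begin{proof}
Let $M$ be a $\frakg'$-module. Let $z_j$ act diagonally on
$\frakg_{\bbC}\otimes M$, and let $z'_j$ act on the second factor. The
operator $\sum z_jz'_j$ is given by an element of
$\End(\frakg_{\bbC})\otimes U(\frakg')$ that does not depend on $M$.

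Suppose that $M$ is irreducible and finite dimensional, with infinitesimal
character $\lambda$. Then $\frakg_{\bbC}\otimes M$ is a direct sum of modules
with infinitesimal characters in $\lambda+\Sigma$, so the operator is zero.
Such modules separate the elements of $U(\frakg')$. Hence the operator is
zero for every $M$. Take $M=U(\frakg')$, and apply the multiplication map
$\frakg_{\bbC}\otimes U(\frakg')\to U(\frakg)$ to the image of $X\otimes1$.
\end{proof}

Let $\calO$ be the ring of entire functions on $\calX$, or equivalently of
$W$-invariant entire functions on $\frakt^*$. We give it the topology of
locally uniform convergence, in which $Z$ is dense. Let $N=|\Sigma|$. Below,
$a$ runs over $\{0,\ldots,N-1\}^n$, and $y^a=y_1^{a_1}\cdots y_n^{a_n}$.

\begin{lemma} \label{LDivision}
There are continuous linear maps $\phi\mapsto\phi_a$ from $\calO$ to $\calO$,
preserving $Z$, such that
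\[
\phi(\lambda+\mu)=\sum_a y^a(\lambda+\mu)\,\phi_a(\lambda)
\qquad(\lambda\in\frakt^*,\ \mu\in\Sigma).
\]
\end{lemma}

\begin{proof}
The polynomial $P_j(t)=\prod_{\mu\in\Sigma}(t-y_j(\lambda+\mu))$ is monic of
degree $N$. Its coefficients, as functions of $\lambda$, lie in $Z$. Write
$\phi=\phi(t_1,\ldots,t_n)$ in the coordinates $y_j$, and divide successively
by $P_1(t_1),\ldots,P_n(t_n)$. Let $\sum_a t^a\phi_a(\lambda)$ be the
remainder. It agrees with $\phi$ when $t_j=y_j(\lambda+\mu)$ for all $j$.

The remainder of an entire function $\psi$ of one variable on division by a
monic polynomial $P$ is
\[
\frac1{2\pi i}\oint\frac{\psi(s)}{P(s)}\,\frac{P(s)-P(t)}{s-t}\,ds,
\]
where the integral is over a large circle. This shows that $\phi_a$ is entire
and depends continuously on $\phi$. If $\phi$ is a polynomial, then so is
$\phi_a$.
\end{proof}

\subsection{}
We can now supply the step used in the proof of Theorem \ref{ThmMain}.

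\begin{prop} \label{PCompact}
Suppose that some non-zero vector of $V$ has compact spectrum. Then there is
a $\lambda_0\in\frakt^*$ such that, for every $v\in V$, the set $S(v)$ is
finite and lies in the image of $\lambda_0+\Lambda$. Moreover, $V$ is a
direct sum of irreducible $(\frakg',K')$-modules.
\end{prop}

\begin{proof}
Let $X\in\frakg$ and $z\in Z$. Lemmas \ref{LKostant} and \ref{LDivision} give
$zX=\sum_a y^aXz_a$. Hence, for $v,w\in V$,
\begin{equation}\label{eqShift}
\langle zXv,w\rangle=\sum_a\langle z_av,(y^aX)^*w\rangle .
\end{equation}

We first show that every vector has compact spectrum. Suppose that $S(v)$ is
compact, and take $w=Xv$. By the continuity in Lemma \ref{LDivision}, there
are a compact set $S'\subset\calX$ and a constant $C$ such that the right
side of \eqref{eqShift} is at most $C\sup_{S'}|z|$ in absolute value, for all
$z\in Z$. Apply this to $z=(y_j^*y_j)^m$. We get
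\[
\int|y_j|^{2m}d\mu_{Xv}\leq C\sup_{S'}|y_j^*y_j|^m\qquad(m\geq1).
\]
So each $y_j$ is bounded on $S(Xv)$, and this set is compact. The vectors
with compact spectrum therefore form a non-zero $\frakg$-submodule of $V$.
Since $G$ is connected, this submodule is $V$.

It follows that $\phi v\in\calH$ is defined for all $\phi\in\calO$ and
$v\in V$, and that it depends continuously on $\phi$. By density,
\eqref{eqShift} remains true with $z$ replaced by any $\phi\in\calO$.

Now suppose that $\phi$ is periodic under $\Lambda$. Put $\psi_0=\phi_0-\phi$,
and $\psi_a=\phi_a$ for $a\neq0$. By Lemma \ref{LDivision},
\begin{equation}\label{eqSystem}
\sum_a y^a(\lambda+\mu)\,\psi_a(\lambda)=0
\qquad(\lambda\in\frakt^*,\ \mu\in\Sigma).
\end{equation}
The ring $\bbC[\frakt^*]$ has a basis over $Z$. This basis remains linearly
independent over $\calO$, because the matrix of its $W$-translates is
generically invertible. Expanding in it turns \eqref{eqSystem} into a finite
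linear system for the $\psi_a$ with coefficients in $Z$. The ring of entire
functions is flat over the polynomial ring. So $(\psi_a)$ is a finite sum of
terms $(\chi r_a)$, where $\chi\in\calO$ and $(r_a)$ is a solution of
\eqref{eqSystem} in $Z$.

For such a solution, $\sum_a y^aXr_a=0$ by Lemma \ref{LKostant}. Thus
\[
\sum_a\langle\chi r_av,(y^aX)^*w\rangle=0
\]
for $\chi\in Z$, and by continuity for $\chi\in\calO$. We conclude that
$\sum_a\langle\psi_av,(y^aX)^*w\rangle=0$. Together with \eqref{eqShift},
this says that
\[
\langle\phi Xv,w\rangle=-\langle\phi v,Xw\rangle .
\]
So $\langle\phi v,w\rangle$ is a $\frakg$-invariant sesquilinear form on $V$.
The module $V$ is irreducible and admissible, and $K$ is connected. By
Schur's lemma the form is a multiple of the inner product. Hence $\phi$ acts
on $V$ by a scalar, and $\phi$ is equal to that scalar on $S(v)$ for every
$v$.

The periodic elements of $\calO$ include the $W$-invariant regular functions
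on the algebraic torus $\frakt^*/\Lambda$. These separate the orbits of
$W\ltimes\Lambda$ on $\frakt^*$. Therefore all the sets $S(v)$ lie in the
image of a single coset $\lambda_0+\Lambda$. That image is closed and
discrete, so the compact set $S(v)$ is finite.

Thus every $v\in V$ is annihilated by an ideal of finite codimension in $Z$.
The $(\frakg',K')$-module that it generates is then admissible and of finite
length, by \cite[3.4.7 and 4.2.1]{W}. This module is unitary, hence
semisimple. So $V$ is a sum of irreducible submodules, and therefore a direct
sum of them.
\end{proof}

\section{Symmetric pairs} \label{SecSym}

We return to the setting of Section \ref{SecSymStatement}. It remains to
deduce $K'$-admissibility from the quadratic equation \eqref{eqQuadric}.

\begin{lemma} \label{LNull}
Let $O\subset\frakp_{\bbC}$ be a nilpotent $K_{\bbC}$-orbit on which
$B(\xi,\sigma\xi)$ vanishes. Then every $K'$-invariant polynomial on
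$\frakp_{\bbC}$ without constant term vanishes on $O$.
\end{lemma}

\begin{proof}
We may assume that $O\neq\{0\}$. By \cite{KR}, any $e\in O$ is the
nilpositive element of an $\mathfrak{sl}_2$-triple whose neutral element $h$
lies in $\frakk_{\bbC}$. Let $Q\subset K_{\bbC}$ be the parabolic subgroup
defined by the non-negative eigenvalues of $\ad h$. Let $\frakp_{\geq2}$ be
the sum of the eigenspaces of $\ad h$ in $\frakp_{\bbC}$ with eigenvalue at
least $2$. By the representation theory of $\mathfrak{sl}_2$, the orbit
$Q\cdot e$ is dense in $\frakp_{\geq2}$.

The symmetric subgroup $K'_{\bbC}$ has an open orbit on $K_{\bbC}/Q$. After
conjugating $e$ we may assume that $K'_{\bbC}Q$ is open. Then
$K'_{\bbC}\cdot\frakp_{\geq2}$ is dense in the closure of $O$. The group $Q$
contains a $\sigma$-stable maximal torus of $K_{\bbC}$, as does every Borel
subgroup. After a further conjugation by $Q$, we may assume that $h$ lies in
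the Lie algebra of this torus. In particular $h$ commutes with $\sigma h$.

Let $\frakp_{a,b}\subset\frakp_{\bbC}$ be the joint eigenspace on which $h$
acts by $a$ and $\sigma h$ acts by $b$. Here $a$ and $b$ are integers. We
have $\sigma\frakp_{a,b}=\frakp_{b,a}$, and $B$ pairs this space perfectly
with $\frakp_{-b,-a}$. The symmetric form $B(\xi,\sigma\eta)$ is zero on
$\frakp_{\geq2}$, by the hypothesis and polarization. Hence
$\frakp_{a,b}=0$ whenever $a\geq2$ and $b\leq-2$.

It follows that every eigenvalue of $h+\sigma h$ on $\frakp_{\geq2}$ is at
least $1$. Since $h+\sigma h\in\frakk'_{\bbC}$, the closure of every
$K'_{\bbC}$-orbit through $\frakp_{\geq2}$ contains $0$. So the polynomials
in question vanish on $K'_{\bbC}\cdot\frakp_{\geq2}$, and hence on $O$.
\end{proof}

\begin{prop} \label{PSym}
If \eqref{eqQuadric} holds, then $\pi$ is $K'$-admissible.
\end{prop}

\begin{proof}
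Let $A$ be the quotient of $S(\frakp_{\bbC})$ by the annihilator of $\gr V$.
The graded algebra $A^{K'}$ is finitely generated. Its homogeneous elements
of positive degree vanish on $\AV(V)$ by Lemma \ref{LNull}, so they are
nilpotent. Hence $A^{K'}$ is finite dimensional. By Hilbert's finiteness
theorem, each $K'$-isotypic component of $\gr V$ is a finitely generated
$A^{K'}$-module, so it is finite dimensional too. Finally, $V\cong\gr V$ as
$K'$-modules, and each $K'$-isotypic component of $V$ is dense in the
corresponding component of $\calH$.
\end{proof}

\end{document}
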